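# Mixing of the pinwheel tiling: all orders and optimal exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the translation action of the Conway–Radin pinwheel tiling is mixing of all orders, and we determine how fast it mixes. For local observables of angular frequency $m$, the optimal decay exponent of correlations is an explicit number $\beta_m\in(0,1/2]$, with $\beta_0=1/2$ and $\inf_m\beta_m=0$. Uniformly over observables that are Hölder continuous in the angle, the rate lies between two powers of the logarithm. Correlations of order four admit no polynomial rate, even for rotation-invariant observables. The proofs combine a variance representation for isotropic systems with the arithmetic of the substitution in the Gaussian integers.

## 1 Introduction

The pinwheel tiling (Radin, 1994) is the standard example of a hierarchical tiling whose tiles occur in infinitely many orientations. Its translation action is uniquely ergodic, and the invariant measure is rotation invariant (Radin, 1995). This distinguishes it from self-similar tilings with finite local complexity under translations, which are never mixing (Solomyak, 1997). Whether the pinwheel is mixing is a question that goes back to Radin's work; see Radin (1997) and the survey of Robinson (2004).

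The known results stop at weak mixing. Moody, Postnikoff and Strungaru (2006) established the circular symmetry of the diffraction. Björklund (2026) shows that ergodic isotropic actions, including the pinwheel, are weakly mixing, and obtains mixing for Gaussian actions from the decay of Bessel functions. Deviations of ergodic averages were analysed by Bufetov and Solomyak (2013) for tilings with finitely many orientations. We are not aware of any rate of mixing for the pinwheel.

This paper makes three contributions.

1. We show that the pinwheel system is mixing of all orders.
2. We compute the optimal decay exponent of correlations for every angular frequency.
3. We show that polynomial decay is lost both when all frequencies are treated together and when four points are correlated.

The first result is soft. It combines the vanishing of matrix coefficients, in the spirit of Howe and Moore (1979), with the argument of Mozes (1992) for Lie group actions. The main new content lies in the other two results. There we use the classical link between variances and spectral measures (Kachurovskii, 1996), the angular substitution matrices of Radin (1995), and the observation of Baake, Frettlöh and Grimm (2007) that the pinwheel lives on a union of rotated square lattices.

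**Notation.** We identify $\mathbb R^2$ with $\mathbb C$ and write $x\cdot y=\operatorname{Re}(x\bar y)$. The closed disc of radius $R$ about $0$ is $B_R$, and $|S|$ is the area of $S$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mu)$, and $\mu(f)=\int f\,d\mu$. We call $f$ centered if $\mu(f)=0$. The $J_\nu$ are the Bessel functions. Positive constants $c,C$ may change from line to line. We set $\varphi=\arg(2+i)$, and recall that $\varphi/\pi$ is irrational.

## 2 The pinwheel as an isotropic system

For $p,w\in\mathbb C$ with $w\ne0$ and $\epsilon\in\{\pm1\}$, let $[p,w,\epsilon]$ be the triangle with vertices $p$, $p+2w$, $p+\epsilon iw$. We call $w$ its *frame* and $\epsilon$ its *chirality*. With $w'=w/(2+\epsilon i)$, the pinwheel rule divides it into the five triangles

$$
\begin{gathered}
[p+2\epsilon iw',-\epsilon iw',-\epsilon],\qquad [p+\epsilon iw',w',-\epsilon],\qquad [p+\epsilon iw',w',\epsilon],\\
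[p+(2+2\epsilon i)w',w',-\epsilon],\qquad [p+(2+2\epsilon i)w',-w',\epsilon].
\end{gathered}\tag{1}
$$

A *tile* is a triangle with $|w|=1$. An *$n$-supertile* is a triangle with $|w|=5^{n/2}$, divided $n$ times. It has area $5^n$. Let $\Omega$ be the compact space of tilings all of whose finite patches are congruent to patches of supertiles. We use two facts from Radin (1994, 1995).

- Every $\mathcal T\in\Omega$ has nested partitions into $n$-supertiles, $n\ge0$.
- There is exactly one translation-invariant Borel probability measure $\mu$ on $\Omega$. In particular, $\mu$ is ergodic and rotation invariant.

**Koopman operators.** Put $U_vf(\mathcal T)=f(\mathcal T-v)$ and $Q_\theta f(\mathcal T)=f(e^{i\theta}\mathcal T)$. These unitary groups are strongly continuous and satisfy

$$Q_\theta U_v=U_{e^{-i\theta}v}Q_\theta. \tag{2}$$

More generally, an *isotropic system* is a probability-preserving action of the orientation-preserving motions of the plane, with strongly continuous Koopman operators as in (2). It is *ergodic* if the translations act ergodically. A function has *frequency* $m\in\mathbb Z$ if $Q_\theta f=e^{im\theta}f$ for all $\theta$. Such functions span a dense subspace of $L^2(\mu)$.

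The spectral theorem gives measures $\sigma_{f,g}$ with $\langle U_vf,g\rangle=\int e^{iv\cdot\xi}\,d\sigma_{f,g}(\xi)$. We write $\sigma_f=\sigma_{f,f}$. The twisted averages, the ergodic averages and their variances are

$$A_{R,\xi}f=\frac1{\pi R^2}\int_{B_R}e^{-i\xi\cdot u}\,U_uf\,du,\qquad A_R=A_{R,0},\qquad V_f(R)=\|A_Rf\|^2 .$$

On $\Omega$ we write $f_{\mathcal T}(x)=f(\mathcal T-x)$ and use two classes of observables.

**(O1) Local observables.** A bounded Borel function $f$ is *local with range* $r\ge1$ if $f(\mathcal T)$ depends only on the tiles meeting $B_r$. For these functions the frequency relation is understood pointwise.

**(O2) Tile observables.** Let $\mathcal B^k$ be the Banach space of pairs $b=(b_+,b_-)$ of $C^k$ functions with $b_\epsilon$ supported in $[0,1,\epsilon]$. For fixed $m$, set

$$\tilde f_{\mathcal T}(x)=w^m\,b_\epsilon\big((x-p)/w\big)\quad\text{for }x\in[p,w,\epsilon]\in\mathcal T,\qquad f_b=\tilde f-\mu(\tilde f).$$

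We call $f_b$ a *$C^k$ tile observable*. It is centered and local with range $1$, and it has frequency $m$.

Our upper bounds hold for the large class (O1). Our lower bounds are attained in the small class (O2).

## 3 Mixing at several speeds

We first describe the results informally. Table 1 summarizes them.

| Correlations | Observables | Decay | Theorem |
|---|---|---|---|
| all orders | bounded | tend to $0$ | 4.2 |
| order two | local, frequency $m$ | optimal exponent $\beta_m$ | 4.3 |
| order two | local, Hölder in the angle | between two powers of $1/\log\lvert v\rvert$ | 4.4 |
| order four | local, rotation invariant | no polynomial rate | 4.5 |

*Table 1: Mixing properties of the pinwheel system.*

**Case (I): One frequency.** For $m\in4\mathbb Z\setminus\{0\}$, define

$$\lambda_m=2|\cos m\varphi|+\sqrt{5+4\cos^2m\varphi}\ <5,\qquad \beta_m=\min\Big\{\tfrac12,\ 4\log_5\frac5{\lambda_m}\Big\}. \tag{3}$$

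For all other $m$, put $\beta_m=1/2$. Correlations in frequency $m$ decay like $|v|^{-\beta_m}$, and this exponent cannot be raised. The two terms in the minimum have different origins. The second measures how slowly the tile orientations equidistribute. The first is forced by arithmetic: inside a supertile, all tiles with a given frame lie on one square lattice.

**Case (II): All frequencies together.** The exponent $\beta_m$ is small when $4\mid m$ and $m\varphi$ is close to $\pi\mathbb Z$. This happens infinitely often, and the uniform rate becomes logarithmic.

**Case (III): Four points.** The hidden lattices correlate the vertices of large parallelograms. Averaging over rotations damps this effect for two points, but not for four.

## 4 Mixing rates for isotropic systems and the pinwheel

The argument has three steps. We first express correlations through the variances of ergodic averages. We then compute these variances from the substitution. Finally, we exhibit large Fourier coefficients on supertiles, which show that the first step is sharp for the pinwheel. All proofs are in the appendices.

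**General isotropic systems.** Let $K_R(v)=|B_R\cap(B_R+v)|/(\pi R^2)^2$. This is a probability density supported in $B_{2R}$ and bounded by $1/(\pi R^2)$.

**Theorem 4.1 (Variance representation).** *In an isotropic system, let $f,g\in L^2(\mu)$ have frequencies $m,m'$. Then*

$$V_f(R)=\int\Big(\frac{2J_1(R|\xi|)}{R|\xi|}\Big)^2d\sigma_f(\xi)=\int\langle U_vf,f\rangle K_R(v)\,dv,\qquad \langle U_vf,f\rangle=\int J_0(|v||\xi|)\,d\sigma_f(\xi). \tag{4}$$

*For $\rho=|v|\ge1$ and an absolute constant $C$,*

$$|\langle U_vf,g\rangle|\le C(1+|m-m'|)\sqrt{W_f(\rho)W_g(\rho)},\qquad W_f(\rho)=\rho^{-1/2}\Big(\|f\|^2+\sum_{1\le2^j\le\rho}2^{j/2}V_f(2^j)\Big). \tag{5}$$

In particular, for $0<\beta<1/2$ we have $\langle U_vf,f\rangle=O(|v|^{-\beta})$ if and only if $V_f(R)=O(R^{-\beta})$. Below the exponent $1/2$, rates of mixing and rates in the mean ergodic theorem therefore coincide.

**Theorem 4.2.** *Every ergodic isotropic system, and in particular the pinwheel system, is mixing of all orders. That is, for bounded $f_0,\dots,f_k$,*

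$$\mu\Big(\prod_{j=0}^kU_{v_j}f_j\Big)\to\prod_{j=0}^k\mu(f_j)\qquad\text{as }\min_{j\ne l}|v_j-v_l|\to\infty .$$

**Case (I): One frequency. Optimal exponents.** From now on we consider the pinwheel system. The next theorem is our main result.

**Theorem 4.3.** *Let $\beta_m$ be as in Section 3.*

*(a) Let $f,g$ be centered local observables of range $r$ and frequencies $m,m'$, both bounded by $1$. Then*

$$|\langle U_vf,g\rangle|\le C_{m,m'}\,r^2\,|v|^{-(\beta_m+\beta_{m'})/2},\qquad |v|\ge1 .$$

*(b) If $\beta_m<1/2$, there is a $C^\infty$ tile observable $f$ of frequency $m$ with*

$$\limsup_{|v|\to\infty}|v|^{\beta_m}|\langle U_vf,f\rangle|>0 .$$

*(c) For every $m\in\mathbb Z$ and $k\ge0$, there is a $C^k$ tile observable $f$ of frequency $m$ with*

$$\limsup_{|v|\to\infty}|v|^{1/2}(\log|v|)^{4k+5}\,|\langle U_vf,f\rangle|=\infty .$$

Thus $\beta_m$ is the optimal exponent for every $m$.

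**Case (II): All frequencies together. Logarithmic decay.** For $s\in(0,1]$, let $\mathcal H_s$ consist of the centered local observables of range $1$ with $|f|\le1$ and $\|Q_\theta f-f\|\le|\theta|^s$ for all $\theta$. Define

$$\omega_s(\rho)=\sup\{|\langle U_vf,g\rangle|:\ f,g\in\mathcal H_s,\ |v|\ge\rho\}.$$

**Theorem 4.4.** *There is an absolute constant $a>0$ such that, for all large $\rho$,*

$$c\,(\log\rho)^{-s}\le\omega_s(\rho)\le C(\log\rho)^{-as}.$$

**Case (III): Four points. No polynomial rate.** Let $\Delta(v,v')=\min\{|v|,|v'|,|v+v'|,|v-v'|\}$ be the smallest distance between two of the points $0,v,v',v+v'$.

**Theorem 4.5.** *For every $k\ge0$ there are $C^k$ tile observables $f_1,\dots,f_4$ of frequency $0$ such that*

$$\limsup_{\Delta(v,v')\to\infty}\big(\log\Delta(v,v')\big)^{8k+7}\,\big|\mu(f_1\cdot U_vf_2\cdot U_{v'}f_3\cdot U_{v+v'}f_4)\big|=\infty .$$

**Remark 4.6.** We do not determine the optimal powers of the logarithm in Theorems 4.3(c), 4.4 and 4.5.

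## 5 Examples

**Slow frequencies.** For $m\in4\mathbb Z\setminus\{0\}$, we have $\beta_m<1/2$ exactly when $\lambda_m>5^{7/8}$. This means $|\cos m\varphi|>0.716\ldots$. By equidistribution, it holds for about 49% of the multiples of four. Table 2 lists some values of (3).

| $m$ | 4 | 8 | 12 | 16 | 20 | 88 |
|---|---|---|---|---|---|---|
| $\lambda_m$ | 2.865 | 4.487 | 4.199 | 3.234 | 4.962 | 4.997 |
| $\beta_m$ | 1/2 | 0.269 | 0.434 | 1/2 | 0.019 | 0.0013 |

*Table 2: Optimal mixing exponents, rounded.*

**Local statistics without a preferred direction.** Consider the indicator that the origin lies in a left-handed tile, or the number of vertices in $B_r$. Both are local and have frequency $0$. After centering, their correlations are $O(|v|^{-1/2})$ by Theorem 4.3(a).

## 6 Conclusion

The pinwheel system is mixing of all orders, and its optimal exponent in each angular frequency is explicit. The exponent is governed either by the equidistribution of orientations or by the square lattices hidden in the substitution. The first mechanism makes the uniform rate logarithmic, and the second rules out polynomial decay at order four. The exact logarithmic factors remain open.

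## A Proofs of the main results

The lemmas on the substitution used here are proved in Appendix B. We put $\Lambda_m=\max\{4,\lambda_m\}$ for $m\in4\mathbb Z\setminus\{0\}$ and $\Lambda_m=4$ otherwise, and define

$$\gamma_m=2\log_5(5/\Lambda_m).$$

Since $4<5^{7/8}$, we have $\beta_m=\min\{1/2,2\gamma_m\}$ for all $m$.

### A.1 Proof of Theorem 4.1

The first formula for $V_f$ follows from the spectral theorem, and the second from expanding the square. By (2),

$$\langle U_vf,g\rangle=\langle Q_\theta U_vf,Q_\theta g\rangle=e^{i(m-m')\theta}\langle U_{e^{-i\theta}v}f,g\rangle .$$

Averaging over $\theta$ gives

$$\langle U_vf,g\rangle=\int\Big[\frac1{2\pi}\int_0^{2\pi}e^{i(m-m')\theta}\,e^{i(e^{-i\theta}v)\cdot\xi}\,d\theta\Big]d\sigma_{f,g}(\xi).$$

The bracket has modulus $|J_{m-m'}(\rho|\xi|)|$, and it equals $J_0(\rho|\xi|)$ if $m=m'$. This proves (4).

Van der Corput's lemma gives $|J_\nu(t)|\le C(1+|\nu|)(1+t)^{-1/2}$ for integer $\nu$. By the Cauchy–Schwarz inequality for spectral measures, it remains to show that

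$$\int(1+\rho|\xi|)^{-1/2}\,d\sigma_f(\xi)\le CW_f(\rho).$$

Since $2J_1(t)/t\ge1/2$ on $[0,1]$, formula (4) yields $\sigma_f(B_{1/R})\le4V_f(R)$. Choose $j_0$ with $2^{j_0}\le\rho<2^{j_0+1}$ and split the plane into three parts.

- The region $|\xi|>1$ contributes at most $\rho^{-1/2}\|f\|^2$.
- For $0\le j<j_0$, the annulus $2^{-j-1}<|\xi|\le2^{-j}$ contributes at most $4(2^{j+1}/\rho)^{1/2}V_f(2^j)$.
- The disc $B_{2^{-j_0}}$ obeys the same bound with $j=j_0$.

Summing proves (5). ∎

### A.2 Proof of Theorem 4.2

For centered $f$, the mean ergodic theorem gives $V_f(R)\to0$, hence $W_f(\rho)\to0$. By (5) and density, the system is mixing.

For higher orders we follow Mozes (1992) and argue by induction on $k$, the case $k=0$ being trivial. Take a sequence of configurations whose mutual distances tend to infinity. After translating, relabelling and passing to a subsequence, we may assume that $v_0=0$, that $D=|v_k|=\max_j|v_j|$, and that $v_j/D\to z_j$. Then $z_0=0$ and $|z_k|=1$. By the induction hypothesis we may also assume that $f_k$ is centered. We must show that $I=\mu(\prod_jU_{v_j}f_j)\to0$.

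Fix $t\in\mathbb R$ and apply $Q_{t/D}$ to the product. By (2),

$$I=\mu\Big(\prod_jU_{v_j}\,U_{(e^{-it/D}-1)v_j}\,Q_{t/D}f_j\Big).$$

Here $(e^{-it/D}-1)v_j\to-itz_j$. Strong continuity and boundedness therefore give

$$I=\mu\Big(f_0\prod_{j\ge1}U_{v_j}U_{-itz_j}f_j\Big)+o(1).$$

Average over $t\in[0,T]$ and apply the Cauchy–Schwarz inequality to remove $f_0$. Then expand the square and apply the induction hypothesis to the $k$ functions $U_{-itz_j}f_j\cdot\overline{U_{-it'z_j}f_j}$. By dominated convergence,

$$\limsup|I|^2\le\frac{\|f_0\|^2}{T^2}\int_0^T\!\!\int_0^T\prod_{j\ge1}\big|\langle U_{-i(t-t')z_j}f_j,f_j\rangle\big|\,dt\,dt' .$$

The factor with $j=k$ tends to zero as $|t-t'|\to\infty$, by mixing. Letting $T\to\infty$ completes the proof. ∎

### A.3 Proof of Theorem 4.3

**(a)** Lemma B.2 gives $V_f(R)\le Cr^2R^{-2\gamma_m}$ for $R\ge1$.

We have $2\gamma_m\ne1/2$. Indeed, $e^{2i\varphi}=(3+4i)/5$, so $\cos m\varphi$ is rational for even $m$. Hence $\Lambda_m$ has degree at most two over $\mathbb Q$, whereas $5^{7/8}$ has degree eight.

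The sum in (5) is thus bounded by a geometric sum with ratio different from one. This gives $W_f(\rho)\le C_mr^2\rho^{-\beta_m}$, and (a) follows. Bounding each term of the sum separately also gives

$$W_f(\rho)\le Cr^2\rho^{-\beta_m}\log(2\rho) \tag{6}$$

with an absolute constant.

**(b)** Here $\Lambda_m=\lambda_m$ and $\beta_m=2\gamma_m$. Take $f$ from Lemma B.4, so that $V_f(R)\ge cR^{-\beta_m}$. If $\langle U_vf,f\rangle=o(|v|^{-\beta_m})$, then (4) would give $V_f(R)=o(R^{-\beta_m})$, a contradiction.

**(c)** Suppose the claim fails. Then, for every $b\in\mathcal B^k$,

$$\sup_v\,|v|^{1/2}\log^{4k+5}(2+|v|)\,|\langle U_vf_b,f_b\rangle|<\infty .$$

Polarization and the uniform boundedness principle yield a constant $B$ such that

$$|\langle U_vf_b,f_b\rangle|\le B\,\|b\|_{C^k}^2\,|v|^{-1/2}\log^{-4k-5}(2+|v|)\qquad(b\in\mathcal B^k,\ v\neq0). \tag{7}$$

Take $n$, $f=f_b$, $L$ and $R$ from Lemma B.5. Define $\Phi=\int_{|\xi|=L}|A_{R,\xi}f|^2\,d\xi$, where the integral is with respect to arc length.

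For each $n$-supertile, (11) holds on an arc of length at least $c/(nR)$. By Jensen's inequality, the average of $\Phi_{\mathcal T}$ over that supertile is at least $cn^{-3}R^{-1}$. Lemma B.3 gives

$$\mu(\Phi)\ge c\,n^{-3}R^{-1}.$$

On the other hand, $\|A_{R,\xi}f\|^2=\int\langle U_vf,f\rangle e^{-i\xi\cdot v}K_R(v)\,dv$. Integrating over the circle and using $|J_0(t)|\le t^{-1/2}$, we obtain

$$\mu(\Phi)=2\pi L\int\langle U_vf,f\rangle\,J_0(L|v|)\,K_R(v)\,dv\le\frac{2L^{1/2}}{R^2}\int_{B_{2R}}|\langle U_vf,f\rangle|\,|v|^{-1/2}\,dv .$$

Now insert (7), together with $L\le Cn^2$, $\|b\|_{C^k}\le C_kn^{2k}$ and $\log R\ge cn$. This gives

$$\mu(\Phi)\le C_kB\,n\cdot n^{4k}\cdot n^{-4k-5}R^{-1}=C_kB\,n^{-4}R^{-1}.$$

For large $n$ the two bounds are incompatible. ∎

### A.4 Proof of Theorem 4.4

For $m\in4\mathbb Z\setminus\{0\}$, formula (3) shows that $\beta_m$ and $\gamma_m$ are both comparable to $\sin^2m\varphi$, with absolute constants.

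**Upper bound.** We use the following consequence of Baker's theorem on linear forms in logarithms (Baker, 1975, Chapter 3). If $z$ is algebraic, $|z|=1$, and $z$ is not a root of unity, then $|z^m-1|\ge c|m|^{-\kappa}$ for some $c,\kappa>0$ and all $m\ne0$. Taking $z=(3+4i)/5$ gives $\beta_m\ge cM^{-2\kappa}$ whenever $|m|\le M$ and $M\ge1$.

For $f\in\mathcal H_s$, let $f_m=\frac1{2\pi}\int_0^{2\pi}e^{-im\theta}Q_\theta f\,d\theta$. These components are centered, local with range $1$, and bounded by $1$. Averaging the identity

$$\|Q_\theta f-f\|^2=\sum_m|e^{im\theta}-1|^2\|f_m\|^2$$

over $\theta\in[0,2/M]$ gives $\sum_{|m|>M}\|f_m\|^2\le(2/M)^{2s}$. Therefore (5) and (6) imply, for $f,g\in\mathcal H_s$ and $|v|=\rho$,

$$|\langle U_vf,g\rangle|\le CM^{-s}+CM^3\log(2\rho)\exp(-cM^{-2\kappa}\log\rho).$$

For $M=\lceil(\log\rho)^{1/(2\kappa+1)}\rceil$, the second term is at most $CM^{2\kappa+4}e^{-cM}$. This proves the upper bound with $a=1/(2\kappa+1)$.

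**Lower bound.** Let $R=\rho^2$. Dirichlet's theorem provides $m\in4\mathbb Z$ with $0<m\le C\sqrt{\log R}$ and $|\sin m\varphi|\le C/\sqrt{\log R}$. Then $\gamma_m\le C/\log R$, and $\lambda_m\ge4$ for large $\rho$. The observable $f$ of Lemma B.4 thus has $V_f(R)\ge c$.

The kernel $K_R$ gives mass at most $\rho^{-2}$ to $B_\rho$. By (4), there is $v$ with $|v|\ge\rho$ and $|\langle U_vf,f\rangle|\ge c/2$. Since $|e^{im\theta}-1|\le2|m\theta|^s$, the function $c'm^{-s}f$ belongs to $\mathcal H_s$ for an absolute $c'>0$. Hence $\omega_s(\rho)\ge cm^{-2s}\ge c(\log\rho)^{-s}$. ∎

### A.5 Proof of Theorem 4.5

Suppose the claim fails. Apply the uniform boundedness principle in each of the four arguments. It gives a constant $B$ such that

$$\Gamma(v,v')=\mu\big(f\cdot\overline{U_vf}\cdot\overline{U_{v'}f}\cdot U_{v+v'}f\big)$$

satisfies $|\Gamma(v,v')|\le B\|b\|_{C^k}^4\log^{-8k-7}(2+\Delta(v,v'))$ for every tile observable $f=f_b$ of frequency $0$.

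Take $n$, $f$ and $R$ from Lemma B.5 with $m=0$, and put $\Psi=\int_{\mathbb C}|A_{R,\xi}f|^4\,d\xi$. For each $n$-supertile, (11) holds on a disc of radius $c/(nR)$. Jensen's inequality and Lemma B.3 give

$$\mu(\Psi)\ge c\,n^{-6}R^{-2}.$$

For $F=f_{\mathcal T}1_{B_R}$, Plancherel's theorem gives

$$\Psi(\mathcal T)=\frac{(2\pi)^2}{(\pi R^2)^4}\iiint F(u)\,\overline{F(u+v)}\,\overline{F(u+v')}\,F(u+v+v')\,du\,dv\,dv'.$$

Taking expectations yields $\mu(\Psi)\le CR^{-6}\iint_{B_{2R}\times B_{2R}}|\Gamma|$. The pairs with $\Delta\le\sqrt R$ form a fraction $O(1/R)$ of this domain. For the other pairs, $\log\Delta\ge cn$. Consequently

$$\mu(\Psi)\le C_kB\,n^{8k}\big(n^{-8k-7}+R^{-1}\big)R^{-2},$$

which contradicts the lower bound for large $n$. ∎

## B Auxiliary results on the substitution

Suppose an $n$-supertile with frame $5^{n/2}e^{i\theta}$ and chirality $\epsilon$ carries the weight $e^{im\theta}h(\epsilon)$. By (1), the weights of its five children sum to $e^{im\theta}(M_mh)(\epsilon)$, where

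$$(M_mh)(\epsilon)=e^{-im\epsilon\varphi}\Big[\big(1+(-1)^m\big)h(\epsilon)+\big(2+(-\epsilon i)^m\big)h(-\epsilon)\Big]. \tag{8}$$

We use the maximum norm on $\mathbb C^2$.

**Lemma B.1.** *For $m\ne0$ we have $\|M_m^n\|\le C\Lambda_m^n$ with an absolute constant. If $m\in4\mathbb Z\setminus\{0\}$, then $M_m$ has a real eigenvalue $\lambda$ with $|\lambda|=\lambda_m$ and an eigenvector $h$ with $|h(\pm1)|=1$. The matrix $M_0$ has the eigenvalues $5$ and $-1$, and the first belongs to the constants.*

*Proof.* If $4\nmid m$, the absolute row sums of (8) are at most $3$. If $4\mid m$, the trace is $4\cos m\varphi$ and the determinant is $-5$. The eigenvalues are then $2\cos m\varphi\pm\sqrt{5+4\cos^2m\varphi}$. They are real and at least $2\sqrt5$ apart, so the spectral projections are uniformly bounded.

Finally, $M_m$ commutes with the antilinear involution $h(\epsilon)\mapsto\overline{h(-\epsilon)}$. Each eigenspace therefore contains a vector with $h(-1)=\overline{h(1)}\ne0$. The statement on $M_0$ is immediate from (8). ∎

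**Lemma B.2.** *Let $f$ be a centered local observable of range $r$ and frequency $m$, with $|f|\le1$. For every $\mathcal T\in\Omega$, every $R\ge1$ and every convex set $D$ of diameter at most $R$,*

$$\Big|\int_Df_{\mathcal T}\Big|\le CrR^{2-\gamma_m},$$

*where $C$ is absolute.*

*Proof.* In a convex set, the points within distance $t$ of the boundary have area at most $t$ times the perimeter. We use this repeatedly.

Let $S$ be an $n$-supertile with frame $5^{n/2}e^{i\theta}$ and chirality $\epsilon$. At points of $S$ further than $r$ from $\partial S$, the function $f_{\mathcal T}$ depends only on the tiles of $S$. Its integral over these points is therefore $e^{im\theta}I_n(\epsilon)$ for a vector $I_n\in\mathbb C^2$ independent of $S$. Comparing $S$ with its children gives

$$I_n=M_mI_{n-1}+e_n,\qquad\|e_n\|\le Cr5^{n/2}.$$

With $e_0=I_0$, we get $I_n=\sum_{j\le n}M_m^{n-j}e_j$. For $m\ne0$, Lemma B.1 and $\Lambda_m\ge4>\sqrt5$ yield

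$$\Big|\int_Sf_{\mathcal T}\Big|\le Cr\Lambda_m^n. \tag{9}$$

For $m=0$, the two eigenvalues of $M_0$ give $\int_Sf_{\mathcal T}=c_05^n+O(r5^{n/2})$ for a constant $c_0$ with $|c_0|\le1$. So (9) holds for $f-c_0$.

Now consider the maximal supertiles contained in $D$. Those of level $j$ lie within distance $5^{(j+2)/2}$ of $\partial D$, so there are at most $CR5^{-j/2}$ of them. Only levels with $5^{j/2}\le R$ occur. The part of $D$ they leave uncovered has area at most $CR$. Hence (9) bounds the integral over $D$ by

$$CrR\sum_{5^{j/2}\le R}(\Lambda_m/\sqrt5)^j\le CrR^{2-\gamma_m}.$$

For $m=0$, this shows that the averages of $f-c_0$ over large discs tend to zero uniformly. Thus $c_0=\mu(f)=0$. ∎

**Lemma B.3.** *Let $\Phi\ge0$ be a bounded Borel function and fix $n$. If $\int_S\Phi_{\mathcal T}\ge t|S|$ for every $n$-supertile $S$ of every $\mathcal T$, then $\mu(\Phi)\ge t$.*

*Proof.* The $n$-supertiles contained in $B_\rho$ cover all but an area $O_n(\rho)$. So $A_\rho\Phi\ge t-o(1)$ uniformly on $\Omega$ as $\rho\to\infty$. Integrate and use $\mu(A_\rho\Phi)=\mu(\Phi)$. ∎

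For the last two lemmas, fix smooth functions $\chi_\epsilon\ge0$ supported in $[0,1,\epsilon]$ with $\int\chi_\epsilon=1$.

**Lemma B.4.** *Let $m\in4\mathbb Z\setminus\{0\}$ and $\lambda_m\ge4$. There is a $C^\infty$ tile observable $f$ of frequency $m$ with $|f|\le C$ and $V_f(R)\ge cR^{-2\gamma_m}$ for all $R\ge1$. The constants are absolute.*

*Proof.* Take $b_\epsilon=h(\epsilon)\chi_\epsilon$ with $h$ from Lemma B.1, and let $f=f_b$. Since $m\ne0$, no centering is needed. By (8), every $n$-supertile $S$ satisfies

$$\Big|\int_Sf_{\mathcal T}\Big|=\lambda_m^n=(5^{n/2})^{2-\gamma_m}.$$

Let $|u|\le R\le5^{n/2}$, and divide the plane into squares $P$ of side $R$. The convex sets $P\cap S$ and $P\cap(S+u)$ differ for at most $C5^{n/2}/R$ squares. Lemma B.2 gives

$$\Big|\int_{S+u}f_{\mathcal T}-\int_Sf_{\mathcal T}\Big|\le C5^{n/2}R^{1-\gamma_m}=C\lambda_m^n\,(R5^{-n/2})^{1-\gamma_m}.$$

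As $\gamma_m<1/2$, this is at most $\lambda_m^n/2$ once $R5^{-n/2}$ is below a small absolute constant. Choose the least such $n$. Averaging over $u\in B_R$ gives $|\int_S(A_Rf)_{\mathcal T}|\ge\lambda_m^n/2$. By the Cauchy–Schwarz inequality and Lemma B.3,

$$V_f(R)\ge\tfrac14(\lambda_m/5)^{2n}\ge cR^{-2\gamma_m}. \qquad∎$$

**Lemma B.5.** *Fix $m\in\mathbb Z$. For infinitely many $n$ there are numbers $L\asymp n^2$ and $R\asymp5^{n/2}/n$ and a tile observable $f=f_b$ of frequency $m$ with*

$$|f|\le C,\qquad\|b\|_{C^k}\le C_kn^{2k}\quad(k\ge0), \tag{10}$$

*and with the following property. For every $n$-supertile $S$ of every $\mathcal T$ there is $\xi_S$ with $|\xi_S|=L$ such that*

$$\frac1{|S|}\int_S\big|(A_{R,\xi}f)_{\mathcal T}\big|\ge\frac cn\qquad\text{whenever }|\xi-\xi_S|\le\frac c{nR}. \tag{11}$$

*Proof.* **Step 1: Lattices.** Let $S=[p,w,\epsilon]$. By induction from (1), every tile $[p',w',\epsilon']$ of $S$ satisfies

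$$w'=\frac{i^l\,w}{(2+i)^j(2-i)^{n-j}}\quad\text{for some }0\le l\le3,\ 0\le j\le n,\qquad p'-p\in w'\,\mathbb Z[i]. \tag{12}$$

For the second assertion, note that each subdivision moves the base point by a Gaussian-integer multiple of the child's frame. Moreover, the frame of every ancestor is a Gaussian-integer multiple of $w'$.

At most $4(n+1)$ frames occur. Hence some frame $w_*$ is shared by at least $5^n/(4(n+1))$ tiles.

**Step 2: Separation of frames.** Let $\tau=4\varphi/\pi$, and choose $n$ such that $n+1$ is a continued fraction denominator of $\tau$. Then $\operatorname{dist}(j\tau,\mathbb Z)\ge1/(2(n+1))$ for $1\le j\le n$. By (12), the arguments of two frames differ by $2j\varphi+l\pi/2$ with $|j|\le n$ and $l\in\mathbb Z$. Therefore distinct frames in $S$ are at distance at least $c/n$.

**Step 3: A large Fourier coefficient.** Let $L=2\pi C_0n^2$ with a large integer $C_0$. Set $b_\epsilon(y)=\chi_\epsilon(y)e^{iL\operatorname{Re}y}$ and $\xi_S=Lw_*$. Then (10) holds. The integral of $\tilde f_{\mathcal T}(x)e^{-i\xi_S\cdot(x-p)}$ over a tile $[p',w',\epsilon']$ equals

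$$(w')^m\,e^{-i\xi_S\cdot(p'-p)}\int\chi_{\epsilon'}(y)\,e^{iL(1-w_*\overline{w'})\cdot y}\,dy .$$

If $w'=w_*$, this equals $w_*^m$, by (12) and $L\in2\pi\mathbb Z$. If $w'\ne w_*$, integration by parts and Step 2 bound it by $Cn/L$.

The integral of $\tilde f_{\mathcal T}$ over each tile is $O(1/L)$, so $|\mu(\tilde f)|\le C/L$. For large $C_0$ and $n$, we conclude that

$$\Big|\int_Sf_{\mathcal T}(x)\,e^{-i\xi_S\cdot x}\,dx\Big|\ge\frac{5^n}{4(n+1)}-\frac{Cn\,5^n}{L}\ge\frac{5^n}{10n}.$$

**Step 4: Localization.** Replacing $S$ by $S+u$ with $|u|\le R$ changes the last integral by at most $CR5^{n/2}$. Take $R=c_15^{n/2}/n$ with $c_1$ small, and average over $u\in B_R$. This gives

$$\int_S\big|(A_{R,\xi_S}f)_{\mathcal T}\big|\ge\frac{5^n}{20n}.$$

Finally, $|A_{R,\xi}f-A_{R,\xi_S}f|\le CR|\xi-\xi_S|$ pointwise, which proves (11). ∎
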